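\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\II}{\mathbf{II}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1.}}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\supp}{supp}

\title[Isometric embeddings below the Janet dimension]{Isometric embeddings with second fundamental form in $L^p$ below the Janet dimension}
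\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the existence of weak solutions of the Gau\ss--Codazzi--Ricci equations in the range of codimensions where this system is overdetermined. For finite $p$, the algebraic Gau\ss{} equation turns out to be the only obstruction, up to a number of normal directions that is linear in the dimension. We first prove that, if the Gau\ss{} equation of a closed Riemannian $n$-manifold is locally solvable in codimension $r$, then every short map into $\R^N$, $N\ge r+C_pn$, is a uniform limit of isometric embeddings of class $C^1\cap W^{2,p}$. We then find the asymptotically optimal codimension in which the Gau\ss{} equation is always solvable. It follows that, for each $2\le p<\infty$, the least dimension in which all closed $n$-manifolds embed isometrically with second fundamental form in $L^p$ is $\big(\frac{3-\sqrt3}{6}+o(1)\big)n^2\approx0.211\,n^2$. For smooth embeddings it is $\big(\frac12+o(1)\big)n^2$.
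\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper deals with isometric immersions whose second fundamental form lies in $L^p$. For $p\ge2$, this is the natural class in which the Gau\ss--Codazzi--Ricci equations hold in the sense of distributions. Its compactness theory is well developed: the equations are weakly continuous in every dimension and codimension when $p>2$, by the work of Chen--Slemrod--Wang \cite{csw-weak} and Chen--Giron \cite{cg}; see also \cite{bls}. A principal motivation for that theory is to construct immersions as weak solutions. This has been carried out for classes of negatively curved surfaces (see \cite{csw,li} and the references therein). Our objective is to decide, for a general metric in high dimension, how large the target has to be for weak solutions to exist.

For smooth immersions of an $n$-manifold, the threshold is the Janet dimension $s_n=\frac{n(n+1)}2$, which is the number of components of the metric. By the Janet--Cartan theorem, analytic metrics embed locally in $\R^{s_n}$, and by Gromov's form \cite{pdr} of Nash's theorem \cite{nash2}, smooth metrics embed globally in dimension $s_n+O(n)$. Below $s_n$ the problem is overdetermined, and a generic smooth metric has no smooth isometric immersion, even locally \cite{gr}. We show that the threshold for weak solutions is less than half as large, and that it is set by the Gau\ss{} equation alone.

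\subsection{Existence of weak solutions of the Gau\ss--Codazzi--Ricci equations}
At almost every point, the second fundamental form of a $W^{2,2}$ isometric immersion solves the Gau\ss{} equation, a system of quadratic equations with the curvature tensor as its right-hand side. Our first result (Theorem \ref{thm1}) is a converse: \emph{Let $p<\infty$, and suppose that the Gau\ss{} equation of a closed Riemannian $n$-manifold has a Lipschitz solution in codimension $r$ near each point. If $N\ge r+C_pn$, then the isometric embeddings of class $C^1\cap W^{2,p}$ are uniformly dense among the short maps into $\R^N$.} Here $C_p$ depends only on $p$. The local solutions need not be compatible with one another, and nothing is assumed about the Codazzi and Ricci equations.

Convex integration has long provided isometric embeddings below the Janet dimension, in class $C^1$ \cite{nash1} and in H\"older classes $C^{1,\alpha}$; see \cite{kallen,cds,cs}, and \cite{inauen,chil} for recent progress. Those constructions do not produce an integrable second fundamental form, and they do not see the Gau\ss{} equation. Gromov \cite{gromov} has raised the question of whether $C^2$ isometric immersions exist well below the Janet dimension, once the Gau\ss{} equation leaves enough room. Our results answer the version of this question in which $C^2$ is replaced by $C^1\cap W^{2,p}$. To our knowledge, no existence theorem for general metrics below the Janet dimension was known even in $W^{2,2}$.

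\subsection{The optimal dimension}
Our second result (Theorem \ref{thm2}) locates the threshold: \emph{Fix $2\le p<\infty$ and $\eps>0$, and let $n$ be large. Every closed Riemannian $n$-manifold has a $C^1\cap W^{2,p}$ isometric embedding into $\R^N$ when $N\ge\big(\frac{3-\sqrt3}6+\eps\big)n^2$. When $N\le\big(\frac{3-\sqrt3}6-\eps\big)n^2$, no $W^{2,2}$ isometric immersion exists near a point with generic curvature.}

The second assertion is a count of dimensions. For the first, we have to show that this count is asymptotically exact, over the reals and for every curvature tensor. Berger--Bryant--Griffiths \cite{bbg} proved that the Gau\ss{} equation is always solvable in codimension $\frac{(n-1)(n-2)}2+2$. We lower the leading coefficient from $\frac12$ to its optimal value.

Thus, for large $n$ and $0.22\,n^2\le N<s_n$, a generic smooth metric carries global weak solutions of the Gau\ss--Codazzi--Ricci equations, although it has no smooth solution on any open set. We do not reach $p=\infty$, and $n$ has to be large in terms of $p$; see Remark \ref{rk-open}.

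\medskip
The paper has five sections. In \S\ref{sec2} we state the theorems and describe the iteration. Its two main steps occupy \S\ref{sec3} and \S\ref{sec4}, and Theorem \ref{thm1} is proved at the end of \S\ref{sec4}. In \S\ref{sec5} we study the Gau\ss{} equation and prove Theorem \ref{thm2}. Two standard constructions, a Nash stage and a graded triangulation, are given in Appendices \ref{appA} and \ref{appB}.

\section{Setting and Main Theorems}\label{sec2}

\subsection{Weak immersions and the Gau\ss{} equation}\label{sec21}
Throughout, $(M,g)$ is a smooth closed Riemannian manifold of dimension $n\ge2$, with Levi-Civita connection $\nabla$. Products of one-forms are symmetric, and $du^2$ denotes the metric induced by $u:M\to\R^N$. The \emph{defect} of a Lipschitz map $u$ is $D_u=g-du^2$. The map is \emph{short} if $D_u\ge0$, and \emph{isometric} if $D_u=0$. We often use the identities
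\begin{gather}
2\nabla_ku\cdot\nabla^2_{ij}u=\nabla_k(D_u)_{ij}-\nabla_i(D_u)_{jk}-\nabla_j(D_u)_{ik},\label{tang}\\
D_{u+\omega}=D_u-2\sym\nabla(\omega\cdot du)+2\,\omega\cdot\nabla^2u-d\omega^2.\label{pert}
\end{gather}

Let $\cR_n$ be the space of algebraic curvature tensors on $\R^n$, which has dimension $\frac{n^2(n^2-1)}{12}$. For a symmetric bilinear form $B$ on $\R^n$ with values in $\R^r$, define $\cG(B)\in\cR_n$ by
\[
\cG(B)_{ijkl}=B_{ik}\cdot B_{jl}-B_{il}\cdot B_{jk}.
\]
Note that $\cG(B\oplus B')=\cG(B)+\cG(B')$. In coordinates, $\cG(\partial^2u)$ is a linear combination of second derivatives of $du^2$, and this identity extends to $u\in W^{2,2}$ by density. The classical computation therefore shows that a $W^{2,2}$ isometric immersion satisfies the \emph{Gau\ss{} equation} $\cG(\II)=\Rm_g$ almost everywhere.

We say that the Gau\ss{} equation is \emph{locally solvable in codimension $r$} if, near each point of $M$, there is a Lipschitz section $b$ of $S^2T^*M\otimes\R^r$ with $\cG(b)=\Rm_g$.

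\subsection{Main theorems}

\begin{thm}\label{thm1}
For every $p\in[2,\infty)$ there is a constant $C_p$ with the following property. Assume that the Gau\ss{} equation of $(M^n,g)$ is locally solvable in codimension $r$, and let $N\ge r+C_pn$. Then every short map $M\to\R^N$ is a uniform limit of isometric embeddings of class $C^1\cap W^{2,p}$.
\end{thm}

By the Gram--Schmidt process, such an embedding has local Darboux frames in $C^0\cap W^{1,p}$. Their connection forms lie in $L^p$ and solve the Gau\ss--Codazzi--Ricci equations in the sense of distributions.

\begin{thm}\label{thm2}
Let $c_*=\frac{3-\sqrt3}6$, $p\in[2,\infty)$, $\eps>0$, and $n\ge n_0(p,\eps)$.
\begin{enumerate}
\item[(i)] If $N\ge(c_*+\eps)n^2$, the conclusion of Theorem \ref{thm1} holds for every smooth closed Riemannian $n$-manifold.
\item[(ii)] If $N\le(c_*-\eps)n^2$, there is a dense open $O(n)$-invariant set $\mathcal O\subset\cR_n$ such that no neighborhood of a point $x$ with $\Rm_g(x)\in\mathcal O$ has a $W^{2,2}$ isometric immersion into $\R^N$.
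\end{enumerate}
\end{thm}

Every element of $\cR_n$ occurs as the curvature of a metric at a point, so the constant $c_*$ in (i) is optimal.

\subsection{The iteration}
For a short map $u\in W^{2,\infty}(M,\R^N)$, set
\[
\rho_u=\big(\tfrac1n\tr_gD_u\big)^{1/2},\qquad\Omega_u=\{\rho_u>0\}.
\]
We write $u\in\cS(L,\Lambda)$ if, almost everywhere,
\[
D_u\ge L^{-1}\rho_u^2\,g,\qquad|\nabla^2u|\le\Lambda,\qquad|\nabla D_u|\le\Lambda\rho_u.
\]
In this case $\rho_u$ is $\Lambda$-Lipschitz. Theorem \ref{thm1} rests on the next proposition, in which the set $\Omega_u$ shrinks faster than the $p$-th power of the Hessian grows.

\begin{prop}\label{prop-iter}
Under the hypotheses of Theorem \ref{thm1}, there are constants $L,A\ge2$ and $C,\Lambda_*,\rho_*>0$ with the following property. If $u\in\cS(L,\Lambda)$, $\Lambda\ge\Lambda_*$, and $\rho_u\le\rho_*$, then there is $u'\in\cS(L,A\Lambda)$, equal to $u$ outside $\Omega_u$, such that
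\[
\rho_{u'}\le\tfrac12\rho_u,\qquad|\Omega_{u'}|\le(2A)^{-p}|\Omega_u|,\qquad\Lambda|u'-u|+|du'-du|\le C\rho_u.
\]
\end{prop}

There are two main steps. In the first, we replace $u$ by a smoothed polyhedron. Near a face of codimension $m$, the defect is then the sum of $n$ squares of exact forms and of a tensor in only $m$ variables. Hence Nash's spirals \cite{nash1} can remove it, to any prescribed order and away from the faces of codimension greater than $p$, while using only $O(n)$ directions at each point. We choose their amplitudes by K\"all\'en's iteration \cite{kallen}. Induction over skeleta, with defects that degenerate at a boundary, appears in \cite{cs}.

In the second step, we place a solution of the Gau\ss{} equation in the unused normal directions. This lets us make the map exactly isometric on Cantor sets of almost full measure, in the spirit of Alberti's theorem \cite{alberti}. On such sets the Codazzi and Ricci equations impose no condition. The error is pushed into the gaps, where the iteration starts again.

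We use the following fact without comment. If $f\in W^{2,\infty}_{\rm loc}(\Omega)$ has bounded Hessian, and $f$ and $\nabla f$ tend to zero at $\partial\Omega$, then the extension of $f$ by zero belongs to $W^{2,\infty}(M)$.

\section{Concentration of the Defect near a Skeleton}\label{sec3}

Let $q=\lfloor p\rfloor+1$ and $j=\min(q-1,n)$. Fix $\kappa>0$ with $(1+\kappa)p<q$, and fix $J\ge1$. For a small parameter $w>0$, put
\[
\lambda=w^{-\kappa},\qquad\delta=w^J,\qquad\epsilon=\delta^2.
\]
In \S\ref{sec3}--\S\ref{sec4}, constants may depend on $(M,g)$, the local solutions of the Gau\ss{} equation, $N,p,\kappa,J$, and the order of differentiation. They never depend on $u$, $\Lambda$, or $w$.

\begin{prop}\label{prop-flat}
There are $\sigma>0$ and an integer $K=K(n,p)\le C(p)\,n$ such that the following holds if $N\ge K$, $w$ is small, and $\Lambda\ge e^{1/w}$. Let $u\in\cS(2,\Lambda)$, and write $\rho=\rho_u$, $\Omega=\Omega_u$, and $\Lambda_1=\lambda\Lambda/(\sigma w)$. Then there are a short map $v\in W^{2,\infty}(M,\R^N)$, smooth in $\Omega$ and equal to $u$ elsewhere, and a family $\mathcal Q$ of closed cubes in normal coordinate charts, locally finite in $\Omega$ and with disjoint interiors, such that:
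\begin{enumerate}
\item[(i)] In $\Omega$, we have $\Lambda|v-u|+|dv-du|\le C\rho$, $0<\rho_v\le2\rho$, $D_v\ge\frac14\rho_v^2g$, and
\begin{equation}\label{vbounds}
|\nabla^{k+2}v|\le C_k\Lambda_1(\Lambda_1/\rho)^k,\qquad|\nabla^kD_v|\le C_k\rho^2(\Lambda_1/\rho)^k\qquad(k\ge0).
\end{equation}
\item[(ii)] The cubes lie in $\Omega$, their sides are comparable to $\delta^{1/3}\rho/\Lambda_1$, and they cover $\Omega$ up to a set of measure at most $C(w^q+\delta^{1/3})|\Omega|$.
\item[(iii)] At each point $x$ of each cube, $|\nabla^kD_v|\le C_k\delta\rho^2(\Lambda_1/\rho)^k$, and there is a unit vector $e\in\R^N$ with $e\cdot\nabla^2v(x)\ge C^{-1}\Lambda_1g$. Moreover, $v$ maps a neighborhood of $x$ into an affine subspace of dimension at most $K$.
\end{enumerate}
\end{prop}

\subsection{Notation}
Set $\ell=\sigma\rho/\Lambda$, which is $\sigma$-Lipschitz. Until $\sigma$ is fixed in Step 1 below, the constants $C$ and $C_k$ do not depend on it. For a function or tensor $F$ on $\Omega$, define pointwise
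\[
\|F\|_k=\sum_{i\le k}(w\ell)^i|\nabla^iF|.
\]
We write $F\prec H$ if $\|F\|_k\le C_{k,\gamma}w^{-\gamma}H$ for all $k$ and all $\gamma>0$. We call $F$ \emph{negligible} if $\|F\|_k=O(w^i)$ for all $i$ and $k$. These bounds, and all terms $o(1)$, are uniform as $w\to0$.

Take the triangulation of $\Omega$ with mesh $\ell$ given by Lemma \ref{lem-mesh}. For each simplex $\tau$ of codimension $m$, choose a vertex $x_\tau$, and let $\ell_\tau=\ell(x_\tau)$ and $\rho_\tau=\rho(x_\tau)$. Let
\[
z_\tau=(t,y)\in\R^m\times\R^{n-m}
\]
be normal coordinates at $x_\tau$ in which the vertices of $\tau$ lie in $\{t=0\}$. In any chart, we identify a simplex with the convex hull of its vertices. Let $d_\tau$ be the Euclidean distance to $\tau$ in the chart $z_\tau$, divided by $w\ell_\tau$; far from $\tau$, put $d_\tau=\infty$.

On balls of radius comparable to $\ell$, we have $g=|dz_\tau|^2+O(\ell^2)$, and two charts differ by a Euclidean motion up to $O(\ell^3)$. The corresponding scaled bounds hold for all derivatives. Since $\ell^2\le e^{-2/w}\rho^2$, these discrepancies remain negligible after division by $\rho^2$ and $\rho^2\ell$, respectively.

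A function $F$ is \emph{$\tau$-basic} if $\ell_\tau\partial_yF$ is negligible. A symmetric tensor is $\tau$-basic if, up to a negligible term, it equals $\sum F_{ab}\,dt_a\,dt_b$ with $\tau$-basic coefficients. A $\tau$-basic object is also basic for every face of $\tau$. All operations below are local, with bounds polynomial in $1/w$, so they preserve these properties.

\subsection{Tubes around the simplices}
Fix a smooth nondecreasing function $\alpha$ with $\alpha=0$ on $(-\infty,1]$, $\alpha=1$ on $[2,\infty)$, and
\begin{equation}\label{flatcut}
|\alpha^{(k)}|\le C_{k,\gamma}(1-\alpha)^{1-\gamma}\qquad(k\ge1,\ 0<\gamma<1).
\end{equation}
The usual construction from $e^{-1/x}$ has this property. Let $\bar R=4^{2n+3}$, and let $T\gg\bar R$ be a large constant. For $1\le R\le\bar R$, define
\begin{align*}
\beta_{m,R}&=\prod_{\codim\tau>m}\alpha\Big(\frac{d_\tau}{RT^{\codim\tau}}\Big)\quad(0\le m\le n),\qquad\beta_{-1,R}=0,\\
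U_\tau(R)&=\big\{d_\tau<\bar RT^{\codim\tau},\ \ d_{\tau'}>RT^{\codim\tau'}\text{ whenever }\codim\tau'>\codim\tau\big\}.
\end{align*}

\begin{lem}\label{lem-tubes}
Let $T$ be large and $w$ small, and let $\codim\tau=m$.
\begin{enumerate}
\item[(a)] If $x\in U_\tau(1)$, $\codim\tau'=m'\le m$, and $d_{\tau'}(x)\le2\bar RT^{m'}$, then $\tau'\supset\tau$. In particular, the sets $U_\tau(1)$ of a given codimension are disjoint.
\item[(b)] Let $P\subset U_\tau(1)$ be a set on which $t/(w\ell_\tau)$ stays in a cube of side $2$. For each $m'\le m$, it meets $U_{\tau'}(1)$ for at most one $\tau'$ of codimension $m'$.
\item[(c)] Each $\beta_{m',R'}$ is smooth, with $\|\beta_{m',R'}\|_k\le C_k$. It is $\tau$-basic on $U_\tau(R)$ if $R\ge2R'$.
\item[(d)] For $R\ge4$, the support of $\beta_{m,R}(1-\beta_{m-1,R/4})$ lies in the union of the sets $U_\tau(R/2)$ with $\codim\tau=m$.
\end{enumerate}
\end{lem}

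\begin{proof}
Up to negligible errors, all distances may be computed in one chart. The simplices are uniformly nondegenerate, so two of them that come within a distance $d\ll\ell$ of a point have a common face within $Cd$ of it. If $\tau'\not\supset\tau$ in (a), this is a proper face of $\tau$, which contradicts $x\in U_\tau(1)$ since $T\gg\bar R$.

If $x\in U_\tau(1)$, then $x$ is much closer to $\tau$ than to its proper faces. In a ball around $x$ of radius much larger than $\dist(x,\tau)$, each $\tau'\supset\tau$ therefore agrees with its tangent cone along $\tau$. Hence $\dist(x,\tau')$ is a $1$-Lipschitz function of $t$ alone. Suppose that $P$ meets $U_{\tau_1}(1)$ at $x$ and also meets $U_{\tau_2}(1)$, where both simplices have codimension $m'$. Then $\tau_2\supset\tau$ by (a), so $d_{\tau_2}(x)\le\bar RT^{m'}+5\sqrt n\le2\bar RT^{m'}$. Applying (a) to $\tau_1$ gives $\tau_2=\tau_1$. This proves (b).

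For (c), consider a point in the support of the product at which the factor of $\tau'$ is not locally constant. This point is much closer to $\tau'$ than to its proper faces. Thus $d_{\tau'}$ is locally the scaled distance to the affine hull of $\tau'$, which is smooth and $\tau'$-basic. On $U_\tau(R)$, every factor with $\tau'\not\supset\tau$ equals $1$, by (a) or because $R\ge2R'$. Finally, (d) follows from the definitions.
\end{proof}

We abbreviate
\[
R_m=4^{n+m+2},\qquad\beta_m=\beta_{m,R_m},\qquad V_\tau=U_\tau(R_m/2)\quad\text{for }m=\codim\tau.
\]

\subsection{Proof of Proposition \ref{prop-flat}}
The argument has four steps.

\step{1} \emph{The smoothed polyhedron.} For each $\tau$, choose an $n$-simplex containing it, and let $I_\tau$ be the affine function of $z_\tau$ that agrees with $u$ at the vertices of this $n$-simplex. The functions
\[
\beta_{m,4^{m+1}}\prod_{0\le m'<m}(1-\beta_{m',4^{m'+1}}),\qquad0\le m\le n,
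\]
add up to $1$. By Lemma \ref{lem-tubes}(a),(d), the $m$-th one splits into a sum of smooth functions $\chi_\tau$ supported in $U_\tau(1)$, with $\codim\tau=m$. Define
\[
u_1=\sum_\tau\chi_\tau I_\tau,\qquad D_1=D_{u_1}.
\]

Work in the chart $z=z_\tau$, and let $A_0=du(x_\tau)$. By \eqref{tang}, we have $|\partial^2u|\le C\Lambda$ and $|A_0^T\partial^2u|\le C\Lambda\rho$ on the simplices near $\tau$. As $\Lambda\ell=\sigma\rho$, Taylor's formula gives, for $\tau'\supset\tau$,
\[
|I_{\tau'}-u|\le C\sigma\rho\ell,\qquad|dI_{\tau'}-A_0|\le C\sigma\rho,\qquad|A_0^T(dI_{\tau'}-A_0)|\le C\sigma\rho^2.
\]
Moreover, up to $O(\ell^3)$, the map $I_{\tau'}-I_\tau$ is affine and vanishes on $\tau$. Put $A_\tau=dI_\tau$ and $f=u_1-I_\tau$. At any point of $U_\tau(1)$ near which only simplices $\tau'\supset\tau$ contribute to $u_1$, we have $f=\sum\chi_{\tau'}(I_{\tau'}-I_\tau)$ and $|t|\le Cw\ell$, so that
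\begin{equation}\label{fbound}
\|f\|_k\le C_k\sigma\rho\,w\ell,\qquad\|A_\tau^Tf\|_k\le C_k\sigma\rho^2w\ell.
\end{equation}
Every $x\in\Omega$ is such a point for some $\tau$, namely the simplex of largest codimension with $x\in\supp\chi_\tau$. Consequently, on $\Omega$,
\begin{equation}\label{D1}
|du_1-du|\le C\rho,\quad|D_1-D_u|\le C\sigma\rho^2,\quad\|D_1\|_k\le C_k\rho^2,\quad\|\nabla^2u_1\|_k\le\frac{C_k\rho}{w\ell}.
\end{equation}

On $V_\tau$, all the functions $\chi_{\tau'}$ are $\tau$-basic, and they vanish unless $\tau'\supset\tau$. In particular, \eqref{fbound} holds there. For small $\sigma$, the constant quadratic form
\[
S=|dz|^2-|A_\tau dz|^2-\tfrac14\rho_\tau^2|dt|^2
\]
is comparable to $\rho_\tau^2|dz|^2$, because $D_u\ge\frac12\rho^2g$. Define
\begin{align*}
(\psi_1,\dots,\psi_n)&=S^{1/2}z-S^{-1/2}A_\tau^Tf,\\
h_\tau&=\tfrac14\rho_\tau^2|dt|^2-df^2-|S^{-1/2}A_\tau^Tdf|^2.
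\end{align*}
Expanding the squares, we find that
\begin{equation}\label{split}
D_1=\sum_{k=1}^nd\psi_k^2+h_\tau+(g-|dz|^2)\qquad\text{on }V_\tau.
\end{equation}
The last term is $\rho_\tau^2$ times a negligible tensor. The tensor $\rho_\tau^{-2}h_\tau$ is $\tau$-basic, and it is within $C\sigma^2$ of $\frac14|dt|^2$.

Choose linear forms $l_1,\dots,l_{s_m}$ on $\R^m$ whose squares are a basis of the quadratic forms and add up to $\frac14|t|^2$. Set $\psi_{n+k}=\rho_\tau l_k(t)$. For a symmetric tensor $h$, define $\mathcal L_k(h)$ by writing the $dt\,dt$ block of $h$ as $\sum_k\mathcal L_k(h)\,d\psi_{n+k}^2$. We now fix $\sigma$ so small that $\frac12\le\mathcal L_k(h_\tau)\le2$ and $|D_1-D_u|\le\frac1{10}\rho^2$.

\step{2} \emph{The amplitudes.} For $m=\codim\tau\le j$, let
\[
\mu_\tau=\frac{\rho_\tau w\ell_\tau}{\lambda},\qquad\xi_i=\xi\Big(\frac t{w\ell_\tau}-i\Big)\quad(i\in\mathbf Z^m),
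\]
where $\xi\in C_c^\infty((-1,1)^m)$ is chosen so that $\sum_i\xi_i^2=1$. For a vector of functions $a=(a_k)_{1\le k\le n+s_m}$ on $V_\tau$, put
\[
\cM_\tau(a)=\sum_k\Big(a_k^2\,d\psi_k^2+\mu_\tau^2\,da_k^2+\mu_\tau^2a_k^2\sum_id\xi_i^2\Big).
\]
In Step 3, this will be the metric induced by a family of spirals. Note that
\begin{equation}\label{cutM}
\cM_\tau(\beta a)=\beta^2\cM_\tau(a)+\mu_\tau^2\big(\beta\,d\beta\,d|a|^2+|a|^2d\beta^2\big).
\end{equation}
Let $\vartheta_0=1$ and $\vartheta_{m+1}=(1-\beta_m^2)\vartheta_m$. Since $x^{1-\gamma}\le\epsilon^{-\gamma}(x+\epsilon)$ for $x\ge0$, and $\epsilon$ is a fixed power of $w$, \eqref{flatcut} implies that
\begin{equation}\label{weights}
1-\beta_m^2\prec1-\beta_m^2+\epsilon,\qquad d\beta_m\prec\frac{1-\beta_m^2+\epsilon}{w\ell},\qquad\vartheta_m\prec\vartheta_m+\epsilon.
\end{equation}

By induction on the codimension, we construct $\tau$-basic vectors $a^\tau$ on $V_\tau$, with $|a^\tau|\le C$ and $a^\tau\prec1$, such that $\beta_{\codim\tau}\,a^\tau$ has compact support in $V_\tau$ and, for $0\le m\le j+1$,
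\begin{equation}\label{ind}
\begin{gathered}
D_1-\sum_{\codim\tau<m}\cM_\tau(\beta_{\codim\tau}\,a^\tau)=\vartheta_mD_1+E_m+F_m,\\
E_m\prec\lambda^{-2}(\vartheta_m+\epsilon)\rho^2,\qquad F_m\prec\epsilon\rho^2.
\end{gathered}
\end{equation}
We also require that $E_m$ vanish where $\beta_{m-1}=1$, and that $\rho_\tau^{-2}E_m$ be $\tau$-basic on $V_\tau$ whenever $\codim\tau\ge m$. For $m=0$, take $E_0=F_0=0$.

Assume that this holds for some $m\le j$, and let $\codim\tau=m$. By Lemma \ref{lem-tubes}(c), $\vartheta=\vartheta_m$ is $\tau$-basic on $V_\tau$. We work on $V_\tau\cap\{\vartheta>\epsilon/2\}$, where $\vartheta\prec\vartheta$. Start with the vector $b$ all of whose entries are $\sqrt\vartheta$. Keeping the first $n$ entries fixed, iterate the substitution
\[
b_{n+k}\longmapsto\Big[\mathcal L_k\Big(\vartheta h_\tau+E_m-\mu_\tau^2\sum_ldb_l^2-\mu_\tau^2|b|^2\sum_id\xi_i^2\Big)\Big]^{1/2}.
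\]
If $b\prec\sqrt\vartheta$, the last three terms inside $\mathcal L_k$ are $\prec\lambda^{-2}\vartheta\rho^2$. The bracket thus lies between $\vartheta/4$ and $4\vartheta$ for small $w$, and the new vector is again $\tau$-basic and $\prec\sqrt\vartheta$. If two inputs differ by a term $\prec\nu\sqrt\vartheta$, the outputs differ by a term $\prec\lambda^{-2}\nu\sqrt\vartheta$. After more than $J/\kappa$ iterations, \eqref{split} gives
\[
\cM_\tau(b)-\vartheta D_1-E_m\prec\epsilon\rho^2.
\]
Here we use that all the tensors inside $\mathcal L_k$ are $\rho_\tau^2$ times basic tensors, so that only their $dt\,dt$ blocks matter.

Set $a^\tau=\alpha(\vartheta/\epsilon)\,b$, extended by zero. Where $\vartheta\le2\epsilon$, each of $\cM_\tau(a^\tau)$, $\vartheta D_1$, and $E_m$ is $\prec\epsilon\rho^2$. Therefore
\[
\cM_\tau(a^\tau)-\vartheta_mD_1-E_m\prec\epsilon\rho^2,\qquad|a^\tau|^2\prec\vartheta_m+\epsilon\qquad\text{on }V_\tau.
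\]
By Lemma \ref{lem-tubes}(d), $\beta_ma^\tau$ has compact support in $V_\tau$, and $\beta_m^2(\vartheta_mD_1+E_m)$ is supported in the disjoint union of these sets. In view of \eqref{cutM}, we obtain the identity in \eqref{ind} for $m+1$, with $F_{m+1}\prec\epsilon\rho^2$ and
\[
E_{m+1}=(1-\beta_m^2)E_m-\sum_{\codim\tau=m}\mu_\tau^2\big(\beta_m\,d\beta_m\,d|a^\tau|^2+|a^\tau|^2d\beta_m^2\big).
\]
This tensor vanishes where $\beta_m=1$. Its bound follows from \eqref{weights} and the inequality $(1-\beta_m^2+\epsilon)(\vartheta_m+\epsilon)\le\vartheta_{m+1}+3\epsilon$. If $\codim\tau''>m$, then $\beta_m$ is $\tau''$-basic on $V_{\tau''}$, and only simplices $\tau\supset\tau''$ contribute there. Hence $\rho_{\tau''}^{-2}E_{m+1}$ is $\tau''$-basic on $V_{\tau''}$, and the induction is complete.

\step{3} \emph{The normal directions.} For $\codim\tau=m\le j$ and $i\in\mathbf Z^m$, call the set
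\[
P_{\tau,i}=V_\tau\cap\big\{t/(w\ell_\tau)\in i+(-1,1)^m\big\}
\]
a \emph{piece} of level $m$. By Lemma \ref{lem-tubes}(b), for each $m'\le m$, it meets $U_{\tau'}(1)$ for at most one $\tau'$ of codimension $m'$. This has two consequences. First, $u_1$ maps the piece into the affine span of the images of at most $m+1$ maps $I_{\tau'}$, which has dimension at most $(j+1)(n+1)$. Second, the scaled transversal coordinate of each such $\tau'$ varies by at most $5\sqrt j$ on the piece. So the piece meets at most $C(j)$ pieces of level at most $m$, itself included.

Set
\[
K=(j+1)(n+1)+2C(j)(n+s_j)\le C(p)\,n.
\]
Treat the pieces one at a time, by increasing level. To each piece assign $2(n+s_m)$ \emph{constant} orthonormal vectors $\nu_{\tau ik},\nu'_{\tau ik}$. Choose them orthogonal to the above affine span, and to the vectors of all earlier pieces that it meets. This is possible because $N\ge K$. Define
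\[
\mathbf n_{\tau ik}=\cos\Big(\frac{\psi_k}{\mu_\tau}\Big)\nu_{\tau ik}+\sin\Big(\frac{\psi_k}{\mu_\tau}\Big)\nu'_{\tau ik},\qquad c_{\tau ik}=\beta_m\xi_ia^\tau_k,\qquad W=\sum_{\tau,i,k}\mu_\tau c_{\tau ik}\mathbf n_{\tau ik}.
\]
By the orthogonality relations and $\sum_i\xi_i^2=1$, we have exactly
\[
du_1\cdot dW=0,\qquad dW^2=\sum_\tau\cM_\tau(\beta_{\codim\tau}\,a^\tau).
\]

\step{4} \emph{Conclusion.} Let $v=u_1+\sqrt{1-\delta}\,W$ in $\Omega$. By \eqref{ind},
\begin{equation}\label{Dv}
D_v=\big(\delta+(1-\delta)\vartheta_{j+1}\big)D_1+(1-\delta)(E_{j+1}+F_{j+1}).
\end{equation}
As $\epsilon=\delta^2$, the norms $\|\cdot\|_k$ of the last term are $o(1)(\delta+\vartheta_{j+1})\rho^2$. Each derivative of a spiral costs at most a factor $C\lambda/(w\ell)=C\Lambda_1/\rho$, and $\mu_\tau$ is comparable to $\rho^2/\Lambda_1$. Together with \eqref{D1} and \eqref{Dv}, this gives (i).

Let $G$ be the set where $d_\tau>2\bar RT^{\codim\tau}$ for all $\tau$ of codimension greater than $j$. Then $|\Omega\setminus G|\le Cw^q|\Omega|$. In the chart of each $n$-simplex $\tau$, take a grid of side $\delta^{1/3}\rho_\tau/\Lambda_1$. Keep the cubes that lie in $G\cap\tau$ at a distance of at least one side from $\partial\tau$. They form a family $\mathcal Q$ satisfying (ii).

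On $G$ we have $\vartheta_{j+1}=0$, so \eqref{Dv} gives the first bound in (iii). No simplex of codimension greater than $j$ contributes to $u_1$ on $G$. The count in Step 3 then shows that $v$ locally takes values in an affine space of dimension at most $K$. Finally, the vector $\tilde e=-\sum c_{\tau ik}\mathbf n_{\tau ik}$ is bounded, and
\[
\tilde e\cdot\nabla^2v=\sum\mu_\tau^{-1}c_{\tau ik}^2\,d\psi_k^2+o(\Lambda_1),\qquad\sum c_{\tau ik}^2\,d\psi_k^2=D_1+o(\rho^2)\qquad\text{on }G.
\]
Hence $\tilde e\cdot\nabla^2v\ge C^{-1}\Lambda_1g$, and we take $e=\tilde e/|\tilde e|$. \qed

\section{Exact Solutions on Cantor Sets: Proof of Theorem \ref{thm1}}\label{sec4}

By the \L{}ojasiewicz inequality \cite[\S2.6]{bcr} and homogeneity, there is an exponent $c=c(n,K)\in(0,\frac13]$ such that
\begin{equation}\label{loj}
\dist\big(B,\cG^{-1}(0)\big)\le C|\cG(B)|^c
\end{equation}
on every bounded set of $\R^K$-valued symmetric forms.

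\subsection{Correction in a cube}

\begin{prop}\label{prop-cantor}
Assume that the Gau\ss{} equation is locally solvable in codimension $r$, that $N\ge n+K+r$, and that $w$ is small. Let $v$ and $Q\in\mathcal Q$ be as in Proposition \ref{prop-flat}. Then there are a map $u'\in W^{2,\infty}(Q,\R^N)$, equal to $v$ near $\partial Q$, and a compact set $Z\subset Q$ with $|Q\setminus Z|\le C\delta^{c/5}|Q|$, such that $D_{u'}\in W^{2,\infty}(Q)$ is nonnegative and vanishes on $Z$, and
\[
D_{u'}\ge C^{-1}\rho_{u'}^2g,\qquad\rho_{u'}\le\rho,\qquad|\nabla^2(u'-v)|\le\Lambda_1,\qquad|\nabla^2D_{u'}|\le C\Lambda_1^2.
\]
\end{prop}

\begin{proof}
Replace $g$ by $\Lambda_1^2g$ and $v$ by $\Lambda_1v$. In these units, the estimates of Proposition \ref{prop-flat} hold with $\Lambda_1=1$, and the side $s_0$ of $Q$ is comparable to $\delta^{1/3}\rho$. The curvature of $g$ and its derivatives are $O(\delta)$. On $Q$ there is a solution $b$ of the Gau\ss{} equation whose Lipschitz norm is $O(\delta)$. We identify the tangent spaces over $Q$ with $\R^n$ by an orthonormal frame with bounded derivatives, and proceed in four steps.

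\step{1} \emph{Models.} Let $a_0$ be the center of $Q$. By Proposition \ref{prop-flat}(iii), the second fundamental form $\II$ of $v$ at $a_0$ takes values in a $K$-dimensional subspace of the normal space, which we identify with $\R^K$. The metric $g-D_v$ has curvature $O(\delta)$, so $|\cG(\II)|\le C\delta$. By \eqref{loj}, there is an $\R^K$-valued form $B_0$ with $\cG(B_0)=0$ and $|B_0-\II|\le C\delta^c$. The Lipschitz field
\[
B(a)=B_0\oplus b(a)\oplus0,\qquad a\in Q,
\]
takes values in $\R^{N-n}$ and solves the Gau\ss{} equation exactly.

A \emph{model} at $a\in Q$ is a map of the form
\[
P(\exp_az)=P(a)+O\big(z-\tfrac16B(z,z)\cdot B(z,\cdot),\ \tfrac12B(z,z)\big),\qquad B=B(a),
\]
where $O$ is an orthogonal $N\times N$ matrix. In the coordinates $z$,
\[
|dP(\zeta)|^2=|\zeta|^2-\tfrac13\big(B(z,z)\cdot B(\zeta,\zeta)-|B(z,\zeta)|^2\big)+O(|z|^4|\zeta|^2).
\]
By the Gau\ss{} equation, this agrees to second order with the expansion of $g$ in normal coordinates. On a cube of side $s$ centered at $a$, a model therefore has bounded derivatives of every order, and $|\nabla^kD_P|\le Cs^{3-k}$ for $k\le2$.

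\step{2} \emph{Inserting a model.} Let $Q'\subset Q$ be a cube with center $a$ and side $s\le C\eta$, where $\eta$ is small. Suppose that a smooth map $f$ satisfies, on $Q'$,
\begin{equation}\label{hyp}
|\nabla^2f|\le C,\qquad|\nabla^kf|\le C\eta s^{2-k}\ \ (k=3,4),\qquad|\nabla^kD_f|\le C\eta s^{2-k}\ \ (k\le2).
\end{equation}
Suppose also that $P$ is a model at $a$ with
\begin{equation}\label{match}
P(a)=f(a),\qquad dP(a)=df\,(df^Tdf)^{-1/2}(a),\qquad|\nabla^2P(a)-\nabla^2f(a)|\le C\eta.
\end{equation}
Then $\omega=P-f$ satisfies $|\nabla^k\omega|\le C\eta s^{2-k}$ for $k\le4$.

Its tangential part $X=\omega\cdot df$ is smaller. Indeed, \eqref{pert} gives $|\nabla^k\sym\nabla X|\le C\eta s^{2-k}$ for $k\le2$. Moreover, $\nabla^2X$ is a linear combination of components of $\nabla\sym\nabla X$ and of $\Rm_g\otimes X$. By \eqref{match}, $X(a)=0$ and $\nabla X(a)$ is symmetric. Integrating from $a$, we obtain $|\nabla^kX|\le C\eta s^{3-k}$ for $k\le3$.

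Put $\theta=\eta^{1/5}$ and $\gamma=\theta s$. The \emph{core} of $Q'$ is the concentric cube of side $(1-\theta)s$, and the \emph{shell} is the rest of $Q'$. Let $0\le\chi\le1$ equal $1$ near the core and be supported in the concentric cube of side $(1-\frac\theta2)s$, with $|\nabla^k\chi|\le C_k\gamma^{-k}$. Applying \eqref{pert} to $\chi\omega$, whose tangential part is $\chi X$, we find that
\begin{equation}\label{insert}
|\nabla^k(\chi\omega)|\le C\theta^3\gamma^{2-k}\ \ (k\le4),\qquad|\nabla^kD_{f+\chi\omega}|\le C\theta^2\gamma^{2-k}\ \ (k\le2).
\end{equation}

\step{3} \emph{The Cantor set.} Let
\[
\eta_i=2^{-i}\delta^c,\qquad\theta_i=\eta_i^{1/5},\qquad s_{i+1}=\tfrac12(1-\theta_i)s_i,\qquad\gamma_i=\theta_is_i,
\]
so that $s_i\le C\eta_i$. The cube $Q$ has generation $0$. The cubes of generation $i+1$ are obtained by cutting the core of each cube of generation $i$ into $2^n$ equal parts. Let $Z$ be the set of points that lie in cubes of all generations. Then $|Q\setminus Z|\le n\sum_i\theta_i\,|Q|\le C\delta^{c/5}|Q|$.

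By Proposition \ref{prop-flat}, the map $f=v$ satisfies \eqref{hyp} on $Q$ with $\eta=\eta_0$. By the choice of $B_0$ and \eqref{tang}, there is a model satisfying \eqref{match}. We insert it as in Step 2.

On a cube of generation $i\ge1$ with center $a$, the current map $f$ is the model of the parent cube. Hence \eqref{hyp} holds with $\eta=\eta_i$, and with constants independent of $i$. The polar factor of $df(a)$ extends to an orthogonal matrix within $Cs_i$ of the matrix of the parent. Since $B$ is Lipschitz, the corresponding model at $a$ satisfies \eqref{match}, and we insert it in turn.

By \eqref{insert}, the resulting maps converge in $C^2$ to a map $\bar v$, smooth outside $Z$, with $|\nabla^2(\bar v-v)|\le C\theta_0^3$ and $D_{\bar v}=0$ on $Z$. On a shell of generation $i$,
\begin{equation}\label{shell}
|\nabla^k\bar v|\le C\gamma_i^{2-k}\ \ (2\le k\le4),\qquad|\nabla^kD_{\bar v}|\le C\theta_i^2\gamma_i^{2-k}\ \ (k\le2).
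\end{equation}

\step{4} \emph{Restoring shortness.} The defect of $\bar v$ has no sign on the shells, and we correct this by a normal displacement. Let $e$ be the vector of Proposition \ref{prop-flat}(iii) at $a_0$, and let $\mathbf e(x)$ be its projection to the normal space of $\bar v$ at $x$. On $Q$ we have $\nabla^2\bar v=\nabla^2v(a_0)+o(1)$. The tangential part of this Hessian is $o(1)$, by \eqref{tang}. Thus
\begin{equation}\label{pos}
C^{-1}g\le\mathbf e\cdot\nabla^2\bar v\le Cg\qquad\text{on }Q\setminus Z.
\end{equation}

Let $\phi_i=\theta_i\gamma_i^2$. Choose $0\le\zeta\le1$ with compact support in the interior of $Q$, equal to $1$ on $\supp\chi_Q$, and with $|\nabla^k\zeta|\le C_k\gamma_0^{-k}$. Define
\[
\phi=\phi_0\zeta^2-\sum_{i\ge0}(\phi_i-\phi_{i+1})\sum_{Q'\text{ of generation }i}\chi_{Q'},\qquad u'=\bar v+\phi\,\mathbf e.
\]
Then $\phi\ge0$, and $\phi=0$ on $Z$. On a shell of generation $i$,
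\[
|\nabla^k\phi|\le C_k\theta_i\gamma_i^{2-k},\qquad|d\phi|^2\le C\theta_i\phi,\qquad|\nabla^k\mathbf e|\le C\gamma_i^{1-k}\ \ (1\le k\le3).
\]
Since $\mathbf e$ is normal, \eqref{pert} gives, on this shell,
\[
D_{u'}=D_{\bar v}+2\phi\,\mathbf e\cdot\nabla^2\bar v-d(\phi\mathbf e)^2,\qquad|d(\phi\mathbf e)|^2\le C\theta_i\phi.
\]
Where $\zeta=1$, we have $\phi\ge\phi_{i+1}\ge C^{-1}\theta_i\gamma_i^2$. By \eqref{shell} and \eqref{pos}, the middle term then dominates, and $D_{u'}$ is comparable to $\phi g$. Where $\zeta<1$, we have $\bar v=v$, so $D_{u'}$ is comparable to $(\rho_v^2+\phi)g$. This proves the lower bound for $D_{u'}$. It also gives $\rho_{u'}\le Cs_0\le\rho$.

Finally, on a shell of generation $i$ and for $k\le2$, both $|\nabla^kD_{u'}|$ and $|\nabla^k(\phi\mathbf e)|$ are at most $C\theta_i\gamma_i^{2-k}$. These bounds tend to zero as we approach $Z$. The remaining assertions follow on returning to the original units.
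\end{proof}

\subsection{Proof of Proposition \ref{prop-iter}}
Choose $C_p\ge3$ with $n+K\le C_pn$, and take $J=5q/c$. Let $L\ge4$ be at least the constant in the lower bound for $D_{u'}$ in Proposition \ref{prop-cantor}. This constant does not depend on $w$. Let $\rho_*$ be given by Lemma \ref{lem-nash}, and let $\Lambda_*=e^{1/w}$.

Given $u\in\cS(L,\Lambda)$, Lemma \ref{lem-nash} yields $\tilde u\in\cS(2,C\Lambda)$ with $\Omega_{\tilde u}=\Omega_u$ and $\rho_{\tilde u}\le\frac14\rho_u$. Apply Proposition \ref{prop-flat} to $\tilde u$, and then Proposition \ref{prop-cantor} in every cube. The resulting map $u'$ satisfies $\Lambda|u'-u|+|du'-du|\le C\rho_u$ and
\begin{gather*}
\rho_{u'}\le\tfrac12\rho_u,\qquad D_{u'}\ge L^{-1}\rho_{u'}^2g,\qquad|\Omega_{u'}|\le Cw^q|\Omega_u|,\\
|\nabla^2u'|+|\nabla^2D_{u'}|^{1/2}\le Cw^{-1-\kappa}\Lambda.
\end{gather*}
A nonnegative function $F$ on $\R$ satisfies $|F'|^2\le2F\sup|F''|$. Applying this along geodesics to $D_{u'}(X,X)$, with $X$ parallel, gives $|\nabla D_{u'}|\le Cw^{-1-\kappa}\Lambda\rho_{u'}$. Hence $u'\in\cS(L,A\Lambda)$ with $A=Cw^{-1-\kappa}$. Since $(1+\kappa)p<q$, we can now fix $w$ so small that $Cw^q\le(2A)^{-p}$. \qed

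\subsection{Proof of Theorem \ref{thm1}}
As $N\ge2n+1$, a short map is a uniform limit of strictly short smooth embeddings. Such an embedding is also strictly short for $(1-\rho_0^2)g$, if $\rho_0<\frac12\rho_*$ is small. By Nash's theorem \cite{nash1}, it is a uniform limit of $C^1$ embeddings that induce this metric. After smoothing, we obtain a smooth embedding $u_0$, close to the given map, whose defect is as close to $\rho_0^2g$ as we wish. Then $u_0\in\cS(L,\Lambda)$ for all large $\Lambda$.

Proposition \ref{prop-iter} produces maps $u_k\in\cS(L,A^k\Lambda)$ with $\rho_{u_k}\le2^{1-k}\rho_0$ and $|\Omega_{u_k}|\le(2A)^{-pk}|M|$. Since $u_{k+1}=u_k$ outside $\Omega_{u_k}$,
\[
\|\nabla^2(u_{k+1}-u_k)\|_{L^p}\le2A^{k+1}\Lambda\,|\Omega_{u_k}|^{1/p}\le2^{1-k}A\Lambda|M|^{1/p}.
\]
The sequence therefore converges in $C^1\cap W^{2,p}$ to an isometric immersion $u$, with $|du-du_0|\le C\rho_0$ and $|u-u_0|\le C/\Lambda$.

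There is $d_0>0$, depending only on $u_0$, such that $|u_0(x)-u_0(y)|\ge\frac12d(x,y)$ when $d(x,y)\le d_0$. If $\rho_0$ was chosen with $C\rho_0<\frac14$, then $u$ separates such pairs of points. If $\Lambda$ is large, $u$ also separates all other pairs, and it is as close to $u_0$ as required. \qed

\section{The Gau\ss{} Equation: Proof of Theorem \ref{thm2}}\label{sec5}

This section is independent of \S\ref{sec3}--\S\ref{sec4}. Its aim is the following algebraic statement.

\begin{prop}\label{prop-gauss}
Let $\eps>0$, let $n$ be large, and let $r\ge(c_*+\eps)n^2$. Then there is an $\R^r$-valued symmetric form $B$ on $\R^n$ such that $\cG(B)=0$ and $d\cG(B)$ maps onto $\cR_n$.
\end{prop}

We first arrange, by a random construction, that the cokernel has small relative dimension. We then remove the cokernel at a small cost.

\subsection{A lemma on four tensor factors}
Let $V_1,\dots,V_4$ be copies of $\CC^k$. Given subspaces $F_{ab}\subset V_a^*\otimes V_b^*$ for $a<b$, a \emph{relation} is an element of the kernel of the sum map
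\[
(F_{12}\otimes F_{34})\oplus(F_{13}\otimes F_{24})\oplus(F_{14}\otimes F_{23})\longrightarrow V_1^*\otimes V_2^*\otimes V_3^*\otimes V_4^*.
\]

\begin{lem}\label{lem-free}
Let $0<\theta<1/\sqrt3$ and $\eta>0$. There is $k$ such that, if each $F_{ab}$ is the annihilator of $\lfloor(1-\theta+\eta)k^2\rfloor$ generic product vectors $x\otimes y$, then the space of relations has dimension at most $\eta^2k^4$.
\end{lem}

We use a fact from free probability: free projections in a tracial von Neumann algebra satisfy $\tr(P\vee Q)=\min(1,\tr P+\tr Q)$; see \cite{vdn}. For a single tensor factor, the asymptotic freeness of random coordinate projections in unbiased bases is known; see \cite{af}.

\begin{proof}
By semicontinuity, it suffices to give one example. Let $k$ be a large prime. The standard basis, the Fourier basis, and the Fourier basis multiplied by $(e^{2\pi ix^2/k})_x$ are mutually unbiased: vectors from different bases have inner products of modulus $k^{-1/2}$. Give the pairs $12,34$ the color $1$, the pairs $13,24$ the color $2$, and the pairs $14,23$ the color $3$, and attach one basis to each color.

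Let $F_{ab}$ be spanned by a random subset of the product basis of its color, each element being kept independently with probability $\theta$. Then $F_{ab}$ is the annihilator of a set of product vectors. With probability tending to $1$, this set has at most $(1-\theta+\eta)k^2$ elements. Let $P_{ab}$ be the orthogonal projection onto $F_{ab}$, acting on the fourfold product, and put
\[
Q_1=P_{12}P_{34},\qquad Q_2=P_{13}P_{24},\qquad Q_3=P_{14}P_{23}.
\]
Writing $\tr$ for the normalized trace, we claim that
\begin{equation}\label{free}
\mathbf E\tr\prod_{s=1}^l(Q_{i_s}-\theta^2)\longrightarrow0\quad(k\to\infty)\qquad\text{if }i_s\ne i_{s+1}\text{ for all }s<l.
\end{equation}

We have $P_{ab}^\circ:=P_{ab}-\theta=\sum_{x,y}\eps^{ab}_{xy}\,p_x\otimes p_y$, where the $\eps^{ab}_{xy}$ are independent centered variables and the $p_x$ project onto the vectors of the relevant basis. Also $Q_1-\theta^2=P_{12}^\circ P_{34}^\circ+\theta P_{12}^\circ+\theta P_{34}^\circ$, and likewise for $Q_2$ and $Q_3$. The product in \eqref{free} is thus a combination of words in the letters $P_{ab}^\circ$, with one or two letters of color $i_s$ at position $s$.

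By the moment--cumulant formula, the expected trace of such a word is a combination, with coefficients independent of $k$, of terms $\prod_{a=1}^4\tr W_a(\pi)$. Here $\pi$ is a partition of the letters into blocks, each consisting of at least two letters with the same pair $ab$. To form $W_a(\pi)$, keep the letters whose pair contains $a$, replace each of them by $p_x$, with one label $x$ for each block, and sum over all labels.

View $W_a(\pi)$ as a cyclic word, and reduce it by two moves that preserve its trace. Adjacent letters of the same color are merged, together with their blocks, since $p_xp_y=\delta_{xy}p_x$. A block with a single letter is deleted, since $\sum_xp_x=1$. If the word becomes empty, its trace is $1$. Otherwise we reach a word of length $\nu$, with distinct adjacent colors and at most $\nu/2$ blocks. Its trace has modulus at most $k^{-1}k^{\nu/2}k^{-\nu/2}=k^{-1}$. Two interlacing blocks of different colors remain interlaced under both moves, so their presence forces the second case.

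Such blocks always exist. Choose positions $s<s'$ in one block, with $s'-s$ minimal over all blocks. A letter at position $s+1$ has a different color. By minimality, its block contains a position outside $[s,s']$, so the two blocks interlace. Two pairs of different colors share an index $a$, and therefore $|\tr W_a(\pi)|\le k^{-1}$ for this $a$. This proves \eqref{free}.

By \eqref{free}, the expected spectral measure of $Q_1+Q_2+Q_3$ converges to that of a sum of three free projections of trace $\theta^2$. The limit has mass $1-3\theta^2$ at $0$. As $\{0\}$ is closed, the expected rank of $Q_1+Q_2+Q_3$ is at least $(3\theta^2-o(1))k^4$. This is also the rank of the sum map, whose domain has expected dimension $3\theta^2k^4$. The expected dimension of the space of relations is thus $o(k^4)$, and a suitable example exists.
\end{proof}

\subsection{Proof of Proposition \ref{prop-gauss}}
There are three steps.

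\step{1} We take $B=(\xi_1\otimes\xi_1,\dots,\xi_r\otimes\xi_r)$ with $\xi_i\in\R^n$, so that $\cG(B)=0$. A tensor $R\in\cR_n$ is orthogonal to the image of $d\cG(B)$ exactly when $R(\xi_i,\cdot,\xi_i,\cdot)=0$ for all $i$. Put
\[
S(x,y,z,v)=R(x,z,y,v)+R(x,v,y,z).
\]
This tensor determines $R$. It is symmetric in $(x,y)$, in $(z,v)$, and under the exchange of the two pairs, and it satisfies
\begin{equation}\label{cyc}
S(x,y,z,v)+S(x,z,y,v)+S(x,v,y,z)=0.
\end{equation}
We need $r$ points $\xi_i$ for which the conditions $S(\xi_i,\xi_i,\cdot,\cdot)=0$ force $S=0$. This property is Zariski open, so it suffices to find complex points. It persists when points are added. It also passes to lower dimensions, by projecting the points and pulling back $S$. We may therefore fix $\theta,\eta,k$ as in Lemma \ref{lem-free} and assume that $\CC^n=V_1\oplus\dots\oplus V_l$, with $V_a=\CC^k$ and $l$ large.

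\step{2} In each $V_a$, take $s_k$ points whose squares span $S^2V_a$. They impose $S(V_a,V_a,\cdot,\cdot)=0$. A point $x+y$, with $x\in V_a$ and $y\in V_b$, then imposes $S(x,y,\cdot,\cdot)=0$. For each $a<b$, take $\lfloor(1-\theta+\eta)k^2\rfloor$ generic points of this form.

Fix $c<d$. Let $\cK$ be the space of quadratic maps
\[
f:\CC^n\to V_c^*\otimes V_d^*,\qquad f(\xi)=S(\xi,\xi,\cdot,\cdot)|_{V_c\times V_d},
\]
where $S$ satisfies the conditions imposed so far. Such a map is determined by the restrictions of $S$ to $V_a\times V_b\times V_c\times V_d$ with $a<b$. When the four indices are distinct, this restriction is a component of a relation, by \eqref{cyc}. Hence, for large $l$,
\[
\dim\cK\le\tfrac12l^2\eta^2k^4+2lk^4\le\eta^2k^2n^2.
\]

\step{3} We now add points $\xi\in\CC^n$, each time replacing $\cK$ by its subspace $\{f(\xi)=0\}$. Let $Y\subset V_c^*\otimes V_d^*$ be the span of all values of the maps in the current space $\cK$. As long as $\dim Y>\eta k^2$, we use one of two operations.

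If the evaluation map $\cK\to Y$ at some point $\xi$ is onto, we add that point. Then $\dim\cK$ drops by more than $\eta k^2$.

Otherwise, let $\xi_0$ be a point where the evaluation map has maximal rank. Near $\xi_0$, there is a continuous nonvanishing $\lambda(\xi)\in Y^*$ with $\lambda(\xi)f(\xi)=0$ for all $f\in\cK$. We add the $2n+1$ points $\xi_0$ and $\xi_0\pm e_i$, where $(e_i)$ is a basis of $\CC^n$. The remaining maps $f$ vanish at $\xi_0$ together with their differentials, so that $f(\xi_0+t\xi)=t^2f(\xi)$. Therefore $\lambda(\xi_0+t\xi)f(\xi)=0$ for small $t\ne0$. Letting $t\to0$ gives $\lambda(\xi_0)f(\xi)=0$ for every $\xi$, so $\dim Y$ drops.

After at most $m=\lfloor\eta n^2\rfloor+(2n+1)k^2$ points, we have $\dim Y\le\eta k^2$. Since product vectors span $V_c\otimes V_d$, at most $\eta k^2$ further points $x+y\in V_c\oplus V_d$ reduce $\cK$ to zero. With these last points fixed, the $m$-tuples that work for the pair $(c,d)$ form a nonempty Zariski open set. Hence a single $m$-tuple works for all pairs at once, and then $S=0$.

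The total number of points is at most
\[
ls_k+\tfrac12l^2(1-\theta+2\eta)k^2+m=\Big(\frac{1-\theta}2+2\eta\Big)n^2+O(n).
\]
As $\frac12(1-\frac1{\sqrt3})=c_*$, it remains to choose $\theta$ close to $1/\sqrt3$ and $\eta$ small. \qed

\subsection{Proof of Theorem \ref{thm2}}
For (i), let $r=\lceil(c_*+\frac\eps2)n^2\rceil$. By Proposition \ref{prop-gauss}, $\cG$ has a smooth right inverse $\Psi$ near $0\in\cR_n$. In a local orthonormal frame on $M$, the field $b=\mu\Psi(\mu^{-2}\Rm_g)$ is a smooth solution of the Gau\ss{} equation, if the constant $\mu$ is large. For large $n$ we have $r+C_pn\le N$, and Theorem \ref{thm1} applies.

For (ii), we may assume that $N\ge n$; let $r=N-n$. The tensor $\cG(B)$ is a linear function of $\sum_aB^a\otimes B^a$, which is a symmetric $s_n\times s_n$ matrix of rank at most $r$. The image of $\cG$ is therefore a semialgebraic set of dimension at most
\[
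\binom{s_n+1}2-\binom{s_n-r+1}2\le\frac{n^4}8-\frac12\Big(\frac1{\sqrt{12}}+\eps\Big)^2n^4+O(n^3).
\]
For large $n$, this is less than $\dim\cR_n=\frac{n^4}{12}+O(n^2)$. Let $\mathcal O$ be the complement of the closure of this image. If $\Rm_g(x)\in\mathcal O$, the Gau\ss{} equation has no solution in codimension $r$ at any point near $x$. The assertion follows from \S\ref{sec21}. \qed

\begin{rk}\label{rk-open}
The constant $C_p$ comes from Step 3 in the proof of Proposition \ref{prop-flat}, and it grows rapidly with $p$. For a fixed $n$, our argument therefore does not give every finite $p$ below the Janet dimension. It also leaves open the existence of $C^{1,1}$ or $C^2$ isometric immersions in this range.
\end{rk}

\appendix

\section{A Nash Stage for Degenerate Defects}\label{appA}

The following lemma is a version of a standard construction; compare \cite{nash1,cds,cs}.

\begin{lem}\label{lem-nash}
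Let $N\ge n+2$ and $L\ge1$. There are $C\ge1$ and $\rho_*>0$ with the following property. If $\Lambda\ge1$, $u\in\cS(L,\Lambda)$, and $\rho=\rho_u\le\rho_*$, then there is $\tilde u\in\cS(2,C\Lambda)$, equal to $u$ outside $\Omega_u$, with $C^{-1}\rho\le\rho_{\tilde u}\le\frac14\rho$ and $\Lambda|\tilde u-u|+|d\tilde u-du|\le C\rho$.
\end{lem}

\begin{proof}
Let $\varsigma>0$ be small. Take a Whitney cover of $\Omega_u$ by balls $B_i=B(x_i,\ell_i)$, with $\ell_i=\varsigma\rho(x_i)/\Lambda$, whose doubles fall into $C(n)$ classes of disjoint balls. Choose $\varphi_i\in C_c^\infty(B_i)$ with $\sum\varphi_i^2=1$ and $|\nabla^k\varphi_i|\le C_k\ell_i^{-k}$. The tensor $H=D_u-(\rho/8L)^2g$ is positive on $\Omega_u$. Write $H(x_i)=\sum_{a=1}^nd\psi_{ia}^2$, where the $\psi_{ia}$ are linear in normal coordinates at $x_i$. Then
\[
\Big|H-\sum_{i,a}\varphi_i^2\,d\psi_{ia}^2\Big|\le C\varsigma\rho^2.
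\]

We add these terms in $nC(n)$ steps, one for each class and each index $a$. Suppose that the current map $v$ satisfies $|dv-du|\le C\rho$, $|\nabla^2v|\le C'\Lambda$, and $|\nabla D_v|\le C'\Lambda\rho$. Here $C'$ denotes constants that may depend on $\varsigma$ and on the earlier steps. Let $\mu$ be large, and mollify $v$ on $B_i$ at the scale $\ell_i/\mu$. For small $\rho_*$, the differential of the mollified map stays close to a fixed linear isometry. Taking smooth functions of this differential, we obtain orthonormal fields $\nu,\nu'$, normal to the mollified map, with
\[
|\nu\cdot dv|\le C'\rho/\mu,\qquad|\nabla\nu|\le C'\Lambda,\qquad|\nabla^2\nu|\le C'\mu\Lambda/\ell_i,
\]
and likewise for $\nu'$. With $h=\rho(x_i)\ell_i/\mu$, add to $v$ the spiral
\[
W=h\varphi_i\big(\cos(\psi_{ia}/h)\,\nu+\sin(\psi_{ia}/h)\,\nu'\big).
\]
Differentiation gives $|dW|\le C\rho$ for large $\mu$, and
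\begin{gather*}
|dv\cdot dW|+|dW^2-\varphi_i^2d\psi_{ia}^2|\le C'\rho^2/\mu,\\
|\nabla^2W|\le C'\mu\Lambda,\qquad|dv\cdot\nabla^2W|\le C'\Lambda\rho.
\end{gather*}
The assumptions on $v$ are thus reproduced, with larger constants.

Choose $\varsigma$ small, and then the successive values of $\mu$ large. The final defect differs from $(\rho/8L)^2g$ by an arbitrarily small multiple of $\rho^2$, and the lemma follows.
\end{proof}

\section{Graded Triangulations}\label{appB}

We use the usual perturbation argument for Delaunay triangulations; see \cite{bdg}.

\begin{lem}\label{lem-mesh}
Let $\ell:M\to[0,\infty)$ be $10^{-4}$-Lipschitz, with $\sup\ell$ sufficiently small, and let $\Omega=\{\ell>0\}$. There is a locally finite simplicial complex with vertices in $\Omega$ that has the following property. For each $x\in\Omega$, in normal coordinates at $x$, the convex hulls of the nearby simplices form a Euclidean triangulation covering $B(0,10\ell(x))$. Its $n$-simplices have diameter at most $3\ell(x)$ and volume at least $c(n)\ell(x)^n$.
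\end{lem}

\begin{proof}
Take a maximal set of points of $\Omega$ in which any two points $x,y$ are at distance at least $\min(\ell(x),\ell(y))$. Move the points one after another, each by at most $\ell/10$. In normal coordinates at the point being moved, consider the points already placed within a distance $10\ell$. We require the new position to be at distance at least $c\ell$ from every affine space spanned by at most $n$ of them, and from every circumsphere of $n+1$ affinely independent ones. The number of these sets is bounded in terms of $n$, so a comparison of volumes shows that this is possible for some $c=c(n)>0$.

Rescale lengths by $\ell$. For points at mutual distance at most $5$, all orientation determinants of $n+1$ points and all in-sphere determinants of $n+2$ points are then bounded away from zero. In each chart, empty spheres near the origin have radius at most $1.3$. Hence the Delaunay triangulation near the origin is uniformly nondegenerate, and it is determined by the signs of these determinants. Nearby rescaled charts differ by a Euclidean motion up to $O(\ell^2)$. They therefore give the same simplices, which define the required complex.
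\end{proof}

\end{document}
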